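\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\bS}{\mathbf S}
\newcommand{\msc}{m_{sc}}
\newcommand{\wt}{\widetilde}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Rigidity of Generalized Wigner Matrices to Order One}
\author{Claude}
\date{Autonomous unpublished manuscript}

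\begin{document}
\maketitle

\begin{abstract}
Let $H$ be an $N\times N$ real symmetric ($\beta=1$) or complex hermitian ($\beta=2$) random matrix with independent centered entries. We assume that the matrix of variances is doubly stochastic, has entries $O(1/N)$ and has a spectral gap, and that the normalized entries of $H$ have bounded fourth moments. We obtain three results, each valid up to the spectral edges.
(1) The error in the local semicircle law, multiplied by $N\eta$, has bounded exponential moments of every order, for all $0<\eta\le 10$.
(2) The largest deviation of the eigenvalue counting function from its semicircle value equals
\[
\frac1\pi\sqrt{\frac2\beta}\Big(\log N-\frac34\log\log N+M_N\Big),
\]
where $M_N$ is tight and has a right tail of exact order $ye^{-2y}$.
(3) For entries with subexponential decay, the same expansion, with a tight remainder, holds for the largest displacement of an eigenvalue from its classical location, measured in units of the local spacing.
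Statement (2) is the Fyodorov--Hiary--Keating prediction for the counting function, up to tightness. To our knowledge it is new even for the GUE.
\end{abstract}

\section{Introduction}

The eigenvalues $\lambda_1\le\dots\le\lambda_N$ of a Wigner matrix repel one another, and so they stay much closer to their classical locations $\gamma_j$ than independent points would. This property is called \emph{rigidity}. It is usually derived from a \emph{local semicircle law}, which compares the Stieltjes transform $m(z)$ of the spectrum with its limit $\msc(z)$ for small $\eta=\im z$. Following the early local laws of \cite{ESY}, Erd\H os, Yau and Yin \cite{EYY} treated generalized Wigner matrices with subexponential entries. With $\hat j=\min(j,N+1-j)$, they showed that
\begin{equation}\label{eyy}
|m(z)-\msc(z)|\le\frac{(\log N)^{C\log\log N}}{N\eta},\qquad
|\lambda_j-\gamma_j|\le \frac{(\log N)^{C\log\log N}}{\hat j^{1/3}N^{2/3}}
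\end{equation}
with very high probability. The powers of $N$ are optimal. This paper determines what should replace the numerators.

Most later progress concerns matrices with identical variances. The numerators were reduced to powers of $\log N$ in \cite{TV2,CMS,GNTT}. Moment bounds of the exact order $(N\eta)^{-1}$ were obtained for subgaussian entries in \cite{CMS} and under $4+\e$ moments in \cite{GNTT}, and the case of four moments was studied in \cite{GNT}. For $\beta$-ensembles, an optimal local law was proved in \cite{BMP}.

The true size of the largest deviation is suggested by the theory of logarithmically correlated fields. Fyodorov, Hiary and Keating \cite{FHK} predicted the expansion $\log N-\frac34\log\log N+O(1)$ for the maximum of the logarithm of the characteristic polynomial of a random unitary matrix; see \cite{FS} for the GUE. The imaginary part of this logarithm is the eigenvalue counting function. For circular ensembles the prediction is a theorem \cite{CMN,PZ}. For self-adjoint matrices less is known. The leading term of the counting function was found by Claeys, Fahs, Lambert and Webb \cite{CFLW} for unitary invariant ensembles. The work closest to ours is that of Bourgade, Lopatto and Zeitouni \cite{BLZ}. They found the leading term in the bulk, for Wigner matrices with identical variances and subexponential entries. For matrices with a Gaussian component they reduced tightness to the GOE and GUE, and they pointed out that tightness was open for these two ensembles. Augeri and Zeitouni \cite{AZ} then obtained the second order term for the real part of the logarithm for Gaussian $\beta$-ensembles.

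We keep the variance profiles of \cite{EYY}, assume only four moments, and prove the following.
\begin{enumerate}
\item The first numerator in \eqref{eyy} can be replaced by a random variable whose exponential moments are all bounded (Theorem \ref{thm:law}).
\item The Laplace transform of the counting function is Gaussian up to a bounded factor, at every energy (Theorem \ref{thm:rig}(i)).
\item The maximal deviation of the counting function is determined up to a tight error, whose right tail has the predicted order $ye^{-2y}$. This holds for the whole spectrum and for its first $J$ eigenvalues, for any $J\ge3$ (Theorem \ref{thm:rig}(ii)). The corresponding statement for the eigenvalues is Corollary \ref{cor:eig}.
\end{enumerate}
We do not prove that the tight error converges in law, and we do not treat the real part of the logarithm.

The proof has three steps. Let $X^\eta$ be the counting function smoothed on the scale $\eta$, and let $\Phi$ be a positive function of a smoothed maximum of $X^\eta$.

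\emph{Step 1. Local law under tilted measures.} By interlacing, changing one row of the matrix changes $\Phi$ by a bounded factor. We use this to prove the local law, with no logarithmic loss, under the measure tilted by $\Phi$ and at the location of the maximum.

\emph{Step 2. Loop equation.} Under the tilted measure, $\partial_\eta X^\eta$ satisfies an approximate Gaussian integration by parts formula. In the bulk its error is $O(N^{-1/2}\eta^{-3/2}+1)$, which has a bounded integral over $1/N\le\eta\le 1$.

\emph{Step 3. Interpolation in the scale.} We replace the scales below $\eta$ by an independent Gaussian field, and let $\eta$ grow from the eigenvalue spacing to order one. By Step 2 the expectation of $\Phi$ changes only by a bounded factor (Theorem \ref{thm:comp}). The known results on Gaussian maxima \cite{Ac,DRZ} then apply.

Several ingredients are borrowed. Loop equations under a tilted measure go back to Johansson \cite{J}, and approximate loop equations for Wigner matrices are used in \cite{BoH}. Our moment recursion follows \cite{LS,GNTT,BMP}, and the use of monotonicity in $\eta$ follows \cite{CMS}. The equation for products of two resolvent entries comes from \cite{EKYY}. Gaussian interpolation of a smoothed maximum appears in \cite{Ch,CCK}, and a scale by scale comparison with a Gaussian field was carried out for the sine-Gordon model in \cite{BH}. We also use entry by entry replacement as in \cite{TV} and a form of Pleijel's inequality, see \cite{ES}.

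\section{Main results}

Let $H=(h_{ij})$ be an $N\times N$ real symmetric ($\beta=1$) or complex hermitian ($\beta=2$) matrix. The entries $h_{ij}$, $i\le j$, are independent and centered, and their laws may depend on $N$. For $\beta=2$ we require $\E h_{ij}^2=0$ for $i\ne j$, which fixes the symmetry class. Put $s_{ij}=\E|h_{ij}|^2$ and $S=(s_{ij})$. We make four assumptions, with positive constants $\delta_0,C_0,\mu$ independent of $N$.
\begin{description}
\item[(A)] $\sum_j s_{ij}=1$ for every $i$.
\item[(B)] The eigenvalue $1$ of $S$ is simple, and all others lie in $[-1+\delta_0,1-\delta_0]$.
\item[(C)] $s_{ij}\le C_0/N$.
\item[(D)] $\E|h_{ij}|^4\le\mu s_{ij}^2$.
\end{description}
Assumptions (A)--(C) are those of \cite{EYY}. They cover all doubly stochastic profiles with $c\le Ns_{ij}\le C$, and many band matrices with a width comparable to $N$. Assumption (D) replaces the much stronger condition used there,
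\begin{equation}\label{subexp}
\P\big(|h_{ij}|>x\sqrt{s_{ij}}\big)\le\vartheta^{-1}e^{-x^\vartheta},\qquad x\ge1,\quad\text{for some }\vartheta>0.
\end{equation}

For $z=E+\ii\eta$, $\eta>0$, let
\[
G(z)=(H-z)^{-1},\qquad m(z)=\frac1N\tr G(z),\qquad
\msc(z)=\int\frac{\varrho_{sc}(x)}{x-z}\,\rd x,\qquad
\varrho_{sc}(x)=\frac{\sqrt{(4-x^2)_+}}{2\pi}.
\]

\begin{theorem}[Optimal local semicircle law]\label{thm:law}
Assume {\rm(A)--(D)}. For every $t>0$ there is a constant $C_t$ such that
\begin{equation}\label{law}
\E\exp\big(tN\eta\,|m(z)-\msc(z)|\big)\le C_t,\qquad |E|\le5,\quad 0<\eta\le10.
\end{equation}
\end{theorem}

A union bound over a grid shows that, for any $\e,K>0$, the inequality $|m-\msc|\le\e\log N/(N\eta)$ holds simultaneously for all such $z$ with $\eta\ge1/N$, with probability $1-O(N^{-K})$.

Next let $n_{sc}(E)=\int_{-\infty}^E\varrho_{sc}$ and
\[
D(E)=\#\{j:\lambda_j\le E\}-Nn_{sc}(E),\qquad \ell(n)=\log n-\tfrac34\log\log n .
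\]

\begin{theorem}[Rigidity to order one]\label{thm:rig}
Assume {\rm(A)--(D)}.

(i) Put $\hat n(E)=1+N\min(n_{sc}(E),1-n_{sc}(E))$. For every real $t$ there is a constant $C_t$ such that, for all $E\in\R$,
\begin{equation}\label{laplace}
C_t^{-1}\,\hat n(E)^{t^2/(2\beta)}\le\E\,e^{t\pi D(E)}\le C_t\,\hat n(E)^{t^2/(2\beta)}.
\end{equation}

(ii) For $3\le J\le N$ let $I_J=\{E:Nn_{sc}(E)\le J\}$, so that $I_N=\R$. Define $M_J$ by
\[
\sup_{E\in I_J}|D(E)|=\frac1\pi\sqrt{\frac2\beta}\,\big(\ell(J)+M_J\big).
\]
There are constants $C,c>0$, independent of $N$ and $J$, such that
\begin{align}
\P(M_J>y)&\le Cye^{-2y},\qquad \P(M_J<-y)\le Ce^{-cy}, && y\ge1,\label{tails}\\
\P(M_J>y)&\ge cye^{-2y}, && 1\le y\le c\sqrt{\log J}.\label{lower}
\end{align}
The same holds with $D$ or $-D$ in place of $|D|$.
\end{theorem}

We define the classical locations by $Nn_{sc}(\gamma_j)=j-\frac12$. Note that $N\varrho_{sc}(\gamma_j)$ is of order $\hat j^{1/3}N^{2/3}$.

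\begin{corollary}[Location of the eigenvalues]\label{cor:eig}
Assume {\rm(A)--(C)} and \eqref{subexp}. Then the two sequences
\begin{equation}\label{eig}
\pi\sqrt{\frac\beta2}\,\max_{j}N\varrho_{sc}(\gamma_j)|\lambda_j-\gamma_j|-\ell(N),
\qquad
\max_j\frac{\hat j^{1/3}N^{2/3}|\lambda_j-\gamma_j|}{\log(1+\hat j)}
\end{equation}
are tight. Under {\rm(A)--(D)} the same is true if the maxima are restricted to $\hat j\ge\log N$.
\end{corollary}

The first quantity in \eqref{eig} was shown to be $o(\log N)$ in \cite[Theorem 1.8]{BLZ}, for identical variances and with the maximum taken over the bulk. Formula \eqref{lower} and the first bound in \eqref{tails} give, for the counting function, the tail asked for in \cite[Problem 1]{BLZ}.

We comment on the hypotheses. The exponent $4$ in (D) cannot be lowered. If the normalized entries have a tail $x^{-a}$ with $2<a<4$, then about $N^{2-a/2}$ entries of $H$ exceed $10$, and the number of eigenvalues outside $[-3,3]$ grows like a power of $N$; compare \cite{ABP}. Assumption (D) still allows a few such entries, so Corollary \ref{cor:eig} needs a further condition for the extreme eigenvalues. Some condition like (B) is also needed, since two independent GUE blocks double the exponent in \eqref{laplace}.

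Constants $C,c$ may depend on $\delta_0,C_0,\mu$ and on the parameters $A,q,t$ introduced below. They never depend on $N$, on the spectral parameters, or on the number $n$ of these parameters. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. We assume that $N$ is large, since for bounded $N$ the results hold after adjusting the constants. We use the inequalities of Rosenthal, Hanson--Wright and Sudakov, as well as decoupling and Gaussian concentration, without further comment; see \cite{Ro,V}.

\section{A priori bounds and reduction to bounded entries}

\subsection{Self-consistent equations}

Let $\bS=\{E+\ii\eta:|E|\le6,\ N^{-1}\le\eta\le10\}$, $\Delta=m-\msc$ and $\alpha(z)=|z+2\msc|=|z^2-4|^{1/2}$. Recall that $\msc+1/\msc=-z$ and $|\msc|\le1$. On $\bS$ we have $|\msc|\asymp1$ and
\begin{equation}\label{msc}
\alpha\asymp\sqrt{\big||E|-2\big|+\eta},\qquad
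\im\msc\asymp\alpha\ \ (|E|\le2),\qquad \im\msc\asymp\eta/\alpha\ \ (|E|\ge2).
\end{equation}
Define
\[
P=1+zm+m^2=(z+2\msc)\Delta+\Delta^2,\qquad \Lambda=\min\big(|m-\msc|,\,|m-1/\msc|\big).
\]
With $\alpha_0=(E^2-4)_+^{1/2}\le\alpha$ we have, in the whole upper half plane,
\begin{equation}\label{Lam}
\Lambda\max(\Lambda,\alpha/2)\le|P|,\qquad |z+2m|\le\alpha+2\Lambda,\qquad
|\im\Delta|\le\Lambda,\qquad |\Delta|\le4\Lambda+\alpha_0 .
\end{equation}
The first two bounds hold because $P=(m-\msc)(m-1/\msc)$ and the two roots are at distance $\alpha$. For the others, note that $\Lambda\ne|\Delta|$ implies $\Lambda\ge\im m+\im\msc+\eta$, and that $\alpha^2\le2(\eta+2\im\msc)^2+\alpha_0^2$. The same observations give $|\Delta|=\Lambda$ if $|\Delta|\le\alpha/2$, and $|\Delta|\le2\Lambda$ if $\eta\ge1$.

Let $G^{(i)}$ be the resolvent of the minor $H^{(i)}$ without row and column $i$, extended by zeros. Let $\E_i$ be the expectation over row $i$. Put
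\[
u_j=\sum_as_{ja}G_{aa},\qquad v_j=G_{jj}-m,\qquad y_j=u_j-m,\qquad \cE=\max_j|u_j-\msc|,
\]
and define $m^{(i)}$, $u_j^{(i)}$, $y_j^{(i)}$ by the same formulas with $G^{(i)}$ in place of $G$. Let
\[
Z_i=-h_{ii}+\sum_{a,b}h_{ia}G^{(i)}_{ab}h_{bi}-u_i^{(i)},\qquad\text{so that}\quad \E_iZ_i=0.
\]
We use the standard identities
\begin{gather}
-\frac1{G_{ii}}=z+u_i^{(i)}+Z_i,\qquad G_{ab}=G^{(i)}_{ab}+\frac{G_{ai}G_{ib}}{G_{ii}},\label{schur}\\
G_{ij}=-G_{ii}\sum_ah_{ia}G^{(i)}_{aj},\qquad G_{ji}=-G_{ii}\sum_aG^{(i)}_{ja}h_{ai}\qquad(i\ne j),\label{off}
\end{gather}
and the Ward identity $\sum_a|G_{ia}|^2=\sum_a|G_{ai}|^2=\im G_{ii}/\eta$. They imply
\begin{equation}\label{rank}
|m-m^{(i)}|+\max_j|u_j-u_j^{(i)}|\lesssim\frac{\im G_{ii}}{N\eta|G_{ii}|}\le\frac1{N\eta}.
\end{equation}
Multiplying the first identity in \eqref{schur} by $G_{ii}$ and averaging over $i$, we get
\begin{equation}\label{Pid}
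P=-\frac1N\sum_iG_{ii}Z_i+\frac1N\sum_{i,j}s_{ij}G_{ij}G_{ji}-\frac1N\sum_iy_iv_i .
\end{equation}

Let $\Pi$ be the projection onto the constant vector $\mathbf 1$, and $S_\perp=S-\Pi$. Then $y=S_\perp v$. For $|\omega|\le1$ put $R_\omega=S_\perp(1-\omega S_\perp)^{-1}=S_\perp+\omega S_\perp(1-\omega S_\perp)^{-1}S_\perp$. The rows of $S_\perp$ have Euclidean norm $O(N^{-1/2})$, so (B) gives
\begin{equation}\label{Rbd}
\max_{i,j}|(R_\omega)_{ij}|\lesssim1/N,\qquad R_\omega\mathbf 1=0 .
\end{equation}

\begin{lemma}\label{lem:stab}
There is $\e_0\in(0,1/4)$, depending on $\delta_0$ and $C_0$, with the following property. If $\cE(z)\le\e_0$ and $d=N^{-1}\sum_i|G_{ii}+(z+u_i)^{-1}|$, then
\[
\max_i|y_i|+\frac1N\sum_i|v_i|\lesssim d,\qquad \Lambda^2\lesssim(1+|z|)\,d .
\]
\end{lemma}

{\it Proof.} Both $|z+u_i|$ and $|z+m|$ are at least $3/4$. Hence $-(z+u_i)^{-1}=-(z+m)^{-1}+\msc^2y_i+O(\cE|y_i|)$. Thus $(1-\msc^2S_\perp)v$ is a multiple of $\mathbf 1$ plus a vector $e$ with $N^{-1}\sum|e_i|\le d+C\cE\max|y_i|$. Applying $R_{\msc^2}$ gives $y=R_{\msc^2}e$. So $\max|y_i|\lesssim d$ if $\e_0$ is small. It follows that $N^{-1}\sum_i|G_{ii}+(z+m)^{-1}|\lesssim d$. This bounds both $N^{-1}\sum|v_i|$ and $|P|/|z+m|$, and $\Lambda^2\le|P|$. \qed

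\subsection{Tilted measures}

We call a probability measure $\Q=W(H)\P$ \emph{$A$-regular} if $W(H)\le AW(H')$ whenever $H$ and $H'$ differ only in one row and the corresponding column. In that case
\begin{equation}\label{reg}
\E_\Q Y\le A\,\E_\Q\E_iY\qquad\text{for all }Y\ge0 .
\end{equation}
For a set $T$ of two indices, let $G_{TT}$ be the corresponding $2\times2$ block of $G$, and let
\[
\Gamma_T=\max\Big(\|G_{TT}\|,\ \|G_{TT}^{-1}\|,\ \max_{i\in T}|G_{ii}|^{-1}\Big)\ge1 .
\]
The next lemma is proved in Section \ref{sec:weak}.

\begin{lemma}[A priori bound]\label{lem:weak}
Let $S$ satisfy {\rm(A)--(C)} and let $q\ge1$. There is $\delta>0$, depending only on $q,\delta_0,C_0$, with the following property. Let $H$ be self-adjoint with independent entries such that
\begin{equation}\label{trunc}
|h_{ij}|\le\delta,\qquad |\E h_{ij}|+\big|\E|h_{ij}|^2-s_{ij}\big|+\E|h_{ij}|^4\le AN^{-2}.
\end{equation}
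Then for every $A$-regular $\Q$, every $z\in\bS$ and every $T$,
\[
\E_\Q\Gamma_T^q\le C,\qquad \Q(\cE>\e_0)\le C(N\eta)^{-q}.
\]
\end{lemma}

We now describe the tilts that we use. For a probability vector $p=(p_1,\dots,p_n)$ put
\[
\pi_r(k_1,\dots,k_r)=\prod_{j=1}^r\Big(p_{k_j}+\sum_{i<j}\delta_{k_ik_j}\Big).
\]
By induction on $r$, $\pi_r/r!$ is a probability measure under which each $k_j$ has law $p$.

\begin{definition}\label{def:adm}
A smooth function $\Phi:\R^n\to(0,\infty)$ is \emph{$A$-admissible} if there is a smooth positive probability vector $p(x)$ such that
\[
|\partial_{k_1}\cdots\partial_{k_r}\Phi|\le A\,\Phi\,\pi_r(k_1,\dots,k_r)\quad(1\le r\le4),\qquad
|\partial_lp_k|\le A\,\pi_2(k,l).
\]
\end{definition}

Translates of $\Phi$ are again $A$-admissible. A shift of $x$ that is bounded in $\ell^\infty$ changes $\Phi$ and each $p_k$ by a bounded factor. The simplest example is $n=1$, $\Phi(x)=e^{tx}$.

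With the principal branch of the logarithm, let
\[
L(z)=\sum_j\log(\lambda_j-z)-N\int\log(x-z)\varrho_{sc}(x)\,\rd x,\qquad\text{so that}\quad \partial_zL=-N\Delta .
\]
Consider points $z_k=x_k+\ii\eta\in\bS$, $1\le k\le n$, with a common imaginary part. We write $\alpha=\alpha(z_1)$ and assume that $A^{-1}\le\alpha(z_k)/\alpha\le A$. A \emph{field} is a random vector $X=X(H)$ of the form
\begin{equation}\label{field}
X_k=-\sigma\im L(z_k)+\re\big[\zeta N\eta\,\Delta(z_k)\big],\qquad \sigma\in\{0,1\},\quad\zeta\in\mathbb C,\quad |\zeta|\le A .
\end{equation}
If $H$ and $H'$ have the same minor $H^{(i)}$, then
\begin{equation}\label{LL}
L(z;H)-L(z;H')=\log G'_{ii}(z)-\log G_{ii}(z).
\end{equation}
The imaginary part of this difference is at most $\pi$ in absolute value. Together with \eqref{rank} this gives
\begin{equation}\label{Xbd}
\max_k|X_k(H)-X_k(H')|\le C .
\end{equation}
Consequently, \emph{for each $k$ the probability measure proportional to $\Phi(X)p_k(X)\,\P$ is $C$-regular.}

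\subsection{Reduction to bounded entries}

We say that an ensemble satisfying (A)--(D) is \emph{bounded} if $|h_{ij}|\le R\sqrt{s_{ij}}$, with a constant $R$ that depends only on the basic parameters.

\begin{proposition}\label{prop:swap}
Let $H$ satisfy {\rm(A)--(D)}. There is a bounded ensemble $\wt H$ with the same $S$ and $\beta$ such that
$\E\Phi(X(H))\asymp\E\Phi(X(\wt H))$ for every field $X$ and every $A$-admissible $\Phi$.
\end{proposition}

{\it Proof.} We first construct $\wt h_{ij}$ with the same mixed moments as $h_{ij}$ up to order three, and with $\P(\wt h_{ij}=0)\ge1/2$. Start from the uniform law on $[-1,1]$ for a real entry, or on the unit disc for a complex entry. Add to its density a small cubic polynomial orthogonal to all polynomials of degree at most two. This gives a variable $w$ with unchanged moments up to order two and with any prescribed, sufficiently small, third moments. Let $\wt h_{ij}=R\sqrt{s_{ij}}\,w$ with probability $(R^2\E|w|^2)^{-1}$, and $\wt h_{ij}=0$ otherwise. The third moments of $h_{ij}/\sqrt{s_{ij}}$ are bounded, so they can be matched when $R$ is large.

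Take $\delta$ from Lemma \ref{lem:weak} with $q=4$, and let $\hat h_{ij}$ be $h_{ij}$ conditioned on $|h_{ij}|\le\delta$. By (D), the two laws are at total variation distance $O(N^{-2})$, and their moments up to order three differ by $O(N^{-2})$. By \eqref{Xbd}, replacing one $h_{ij}$ by $\hat h_{ij}$ multiplies $\E\Phi$ by $1+O(N^{-2})$. So we may replace all entries in this way.

Next we replace the $\hat h_{ij}$ by the $\wt h_{ij}$, one at a time. Every intermediate matrix satisfies \eqref{trunc}. Fix a position $(a,b)$ and a set $T\supset\{a,b\}$. Let $H(h)$ be the current matrix with the value $h$ at this position, and let $V$ be the $T\times T$ block of $H(h)-H(0)$. Below, $G$, $\Gamma_T$, $\Phi$ and $p$ refer to $H(0)$. If $|h|\Gamma_T\le1/2$, then $L$ changes by $\tr\log(1+G_{TT}V)$, and $N\eta\Delta$ changes by $-\eta\partial_z$ of this quantity. Since $\eta\|\partial_zG_{TT}\|\le\Gamma_T$, we obtain
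\[
X_k(H(h))-X_k(H(0))=\mathcal P_{k,1}+\mathcal P_{k,2}+\mathcal P_{k,3}+O\big(|h|^4\Gamma_T(z_k)^4\big).
\]
Here $\mathcal P_{k,j}$ is a homogeneous polynomial of degree $j$ in $h,\bar h$ with coefficients $O(\Gamma_T(z_k)^j)$. The same formula holds if $|h|\Gamma_T>1/2$, because the left side is bounded by \eqref{Xbd}. Distinguishing the same two cases, a product of up to four such increments, with indices $k_j$, equals its Taylor polynomial of degree three up to $O(|h|^4\max_j\Gamma_T(z_{k_j})^4)$. Taylor's formula for $\Phi$ therefore gives
\[
\Phi(X(H(h)))=\Phi+\mathcal P(h,\bar h)+O(|h|^4\mathcal M),\qquad \mathcal M=\Phi\sum_kp_k\Gamma_T(z_k)^4,
\]
where $\mathcal P$ has degree three, no constant term, and coefficients $O(\mathcal M)$. Hence the expectations for $h=\hat h_{ab}$ and $h=\wt h_{ab}$ differ by $O(N^{-2}\E\mathcal M)$.

Since $\P(\wt h_{ab}=0)\ge1/2$, $\E\mathcal M$ is at most twice the expectation of the same expression at $H(\wt h_{ab})$. Lemma \ref{lem:weak}, applied to the measure proportional to $\Phi p_k\P$ for each $k$, bounds this by $C\,\E\Phi(X(H(\wt h_{ab})))$. Thus each of the $N(N+1)/2$ replacements multiplies $\E\Phi$ by $1+O(N^{-2})$. \qed

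\section{Optimal error bound in the local semicircle law}\label{sec:strong}

Fix a bounded ensemble, a field $X$ and an $A$-admissible $\Phi$. We write $\Phi$ and $p_k$ for their values at $X(H)$. For a random function $Y(z)$ define
\begin{equation}\label{norm}
\|Y\|_q^q=\frac1{\E\Phi}\,\E\Big[\Phi\sum_kp_k|Y(z_k)|^q\Big].
\end{equation}
For quantities that depend on $r\le3$ of the points $z_k$, we use the same definition with $\pi_r/r!$ in place of $p$. Each index has marginal $p$, so H\"older's inequality applies to products of factors evaluated at different points. Lemma \ref{lem:weak} gives, for all $q$ and $K$,
\begin{equation}\label{apri}
\|\Gamma_T\|_q\le C_q,\qquad \|\mathbf 1(\cE>\e_0)\|_q\le C_{q,K}(N\eta)^{-K}.
\end{equation}

For a fixed $i$, a prime refers to the matrix $H'$ obtained from $H$ by resampling row and column $i$. By \eqref{Xbd} and symmetry, $\|Y'\|_q\asymp\|Y\|_q$. Put
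\[
\xi_i=\big(1+|G_{ii}|+|G_{ii}'|\big)^2\big(|Z_i|+|Z_i'|+\eta|\partial_zZ_i|+\eta|\partial_zZ_i'|\big).
\]
From \eqref{schur} and \eqref{LL},
\begin{equation}\label{GG}
G_{ii}-G_{ii}'=G_{ii}G_{ii}'(Z_i-Z_i'),\qquad
N(m-m')=G_{ii}\Big[\frac{\partial_zG'_{ii}}{G'_{ii}}(Z_i-Z_i')+\partial_z(Z_i-Z_i')\Big].
\end{equation}
We have $\eta|\partial_zG_{ii}'|\le|G_{ii}'|$, and $|\log a-\log b|\lesssim|a-b|/\min(|a|,|b|)$ for $a,b$ in the upper half plane. Therefore, at the point $z_k$,
\begin{equation}\label{diff}
|G_{ii}-G_{ii}'|+N\eta|m-m'|+|X_k-X_k'|\lesssim\xi_i(z_k).
\end{equation}
Finally, set
\[
\Psi^2=\frac{\alpha}{N\eta}+\frac1{(N\eta)^2}\gtrsim\frac1N .
\]

\begin{proposition}\label{prop:strong}
For every $q\ge1$ and every $i$,
\begin{equation}\label{strong}
\|\Lambda\|_q\lesssim\frac1{N\eta},\qquad \|\xi_i\|_q+\big\|\max_j|y_j|\big\|_q\lesssim\Psi .
\end{equation}
If $n=1$, then moreover
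\begin{equation}\label{refined}
\|P\|_q\lesssim\Psi\Big(\frac{\im\msc}{N\eta}+\frac1{(N\eta)^2}\Big)^{1/2}.
\end{equation}
\end{proposition}

{\it Proof.} Let $q$ be an integer, and put
\[
\Theta=\|P\|_{2q},\qquad \psi^2=\frac{\|\im m\|_{4q}}{N\eta}+\frac1{(N\eta)^2}+\frac1N,\qquad
\psi_1^2=\Psi^2+\frac{\sqrt\Theta}{N\eta}.
\]
By \eqref{Lam}, $\|\Lambda\|_{4q}\le\sqrt\Theta$ and $\im m\le\alpha+\Lambda$. Hence $\psi\lesssim\psi_1$.

The Hilbert--Schmidt norms of $G^{(i)}$ and $\eta\,\partial_zG^{(i)}$ are at most $(N\im m^{(i)}/\eta)^{1/2}$. The Hanson--Wright inequality for row $i$, together with \eqref{reg} and \eqref{rank}, gives $\|Z_i\|_{8q}+\|\eta\partial_zZ_i\|_{8q}\lesssim\psi$. By \eqref{apri}, $\|\xi_i\|_{6q}\lesssim\psi$.

On $\{\cE\le\e_0\}$, \eqref{schur} and \eqref{rank} give $d\lesssim N^{-1}\sum_i|G_{ii}|(|Z_i|+(N\eta)^{-1})$. We use Lemma \ref{lem:stab} on this event and \eqref{apri} on its complement, and find
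\[
\big\|\max_j|y_j|\big\|_{6q}+\Big\|\frac1N\sum_j|v_j|\Big\|_{6q}\lesssim\psi .
\]
The second term of \eqref{Pid} is at most $C_0\im m/(N\eta)$. Thus $P=-N^{-1}\sum_iG_{ii}Z_i$ up to an error of norm $O(\psi^2)$ in $\|\cdot\|_{2q}$. With $F_{ik}=\Phi p_k\,(G_{ii}P^{q-1}\bar P^q)(z_k)$ we obtain
\[
\Theta^{2q}=-\frac1{N\,\E\Phi}\sum_{i,k}\E\big[Z_i(z_k)(F_{ik}-F_{ik}')\big]+O(\psi^2\Theta^{2q-1}).
\]
We could subtract $F_{ik}'$ because it does not depend on row $i$ of $H$, and $\E_iZ_i=0$.

The difference $F_{ik}-F_{ik}'$ has three contributions. By \eqref{diff} and Definition \ref{def:adm},
\[
|\Phi p_k-(\Phi p_k)'|\lesssim\Phi\sum_l\pi_2(k,l)\,\xi_i(z_l),\qquad |G_{ii}-G_{ii}'|\lesssim\xi_i .
\]
These two contribute $O(\psi^2\Theta^{2q-1})$. Here we use H\"older's inequality with the norm $\|\cdot\|_{2q}$ for each factor $P$, and $\|\cdot\|_{6q}$ for each of $Z_i$, $\xi_i$, $G_{ii}$. For the third, \eqref{Lam} gives
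\[
|P-P'|=|m-m'|\,|z+m+m'|\lesssim\frac{\xi_i}{N\eta}(\alpha+\Lambda+\Lambda').
\]
Using also $\|\Lambda\|_{4q}\le\sqrt\Theta$, it contributes $O(\psi^2\psi_1^2\Theta^{2q-2})$. Altogether $\Theta^2\lesssim\psi^2\Theta+\psi^2\psi_1^2$, and so
\begin{equation}\label{rec}
\Theta\lesssim\psi\psi_1\lesssim\Psi^2+\frac{\sqrt\Theta}{N\eta}.
\end{equation}
Hence $\Theta\lesssim\Psi^2$ and $\psi\lesssim\psi_1\lesssim\Psi$. We now use $\Lambda\lesssim|P|/\alpha$ if $N\eta\alpha\ge1$, and $\Lambda\le|P|^{1/2}$ otherwise. Since $q$ is arbitrary, this proves \eqref{strong}. For $n=1$ we insert $\|\im m\|_{4q}\le\im\msc+C/(N\eta)$ into the first inequality of \eqref{rec}. As $\im\msc\gtrsim\eta$, this gives \eqref{refined}. \qed

{\it Proof of Theorem \ref{thm:law}.} Let $z\in\bS$. Take $n=1$, $\Phi(x)=e^x$, $\sigma=0$ and $\zeta=-\ii s$, with $|s|\le t$. For a bounded ensemble, \eqref{Lam} and \eqref{strong} give
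\[
\Big|\frac{\rd}{\rd s}\log\E\,e^{sN\eta\im\Delta}\Big|\le N\eta\|\Lambda\|_1\le C_t .
\]
Therefore $\E\exp(tN\eta|\im\Delta|)\le C_t$. If $\eta\ge1$, then $|\Delta|\le2\Lambda$, and the same argument applies to $\re\Delta$. By Proposition \ref{prop:swap} these bounds hold under (A)--(D). This proves \eqref{law} for $\eta\ge1$. The bound for $\im\Delta$ extends to $\eta<1/N$, because $\eta\im m(E+\ii\eta)$ increases with $\eta$.

For $\eta<1$, we express $\partial_z\Delta$ through $\im\Delta$ on a circle and integrate from $E+\ii$. This gives
\[
N\eta|\Delta(z)|\le N|\Delta(E+\ii)|+C\int_\eta^1\frac{\eta\,\rd s}{s^2}\int_0^{2\pi}Ns\,\big|\im\Delta\big(E+\ii s+\tfrac s2e^{\ii\theta}\big)\big|\,\rd\theta .
\]
The measure $\eta s^{-2}\rd s\,\rd\theta$ has bounded mass, so Jensen's inequality yields \eqref{law}. \qed

\section{Comparison with a Gaussian field}

Let $N^{-2/3}\le\kappa\le1$. We consider the \emph{window} $[-2+\kappa,-2+2\kappa]$, in which the eigenvalue spacing is of order
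\[
\eta_*=\frac1{N\sqrt\kappa}\in[N^{-1},\kappa].
\]
Let $x_1,\dots,x_n$ be any points of the window. For $\eta\ge\eta_*$, let $g^\eta$ be a centered Gaussian vector, independent of $H$, with covariance
\begin{equation}\label{cov}
\mathcal C_{kl}(\eta)=\frac1\beta\log\frac{|x_k-x_l+2\ii\min(\eta,\kappa)|}{|x_k-x_l+2\ii\eta_*|}.
\end{equation}
This matrix is positive semidefinite, since its derivative in $\eta$ is a multiple of the Poisson kernel. We write $g=g^\kappa$.

\begin{theorem}[Gaussian comparison]\label{thm:comp}
Assume {\rm(A)--(D)}. Let $X$ be the field \eqref{field} at the points $x_k+\ii\eta_*$, with $\sigma=1$ and $|\zeta|\le A$. For every $A$-admissible $\Phi$,
\[
C^{-1}\,\E\Phi(g)\le\E\Phi(X)\le C\,\E\Phi(g),
\]
where $C$ depends only on $A,\delta_0,C_0,\mu$.
\end{theorem}

By Proposition \ref{prop:swap} we may assume in this section that the ensemble is bounded. We may also assume $\zeta=0$. Indeed, if $\zeta$ is replaced by $s\zeta$, $0\le s\le1$, then the derivative of $\log\E\Phi(X)$ in $s$ is at most $CN\eta_*\|\Delta\|_1$ in absolute value. This is bounded by \eqref{strong}, since $|\Delta|\le4\Lambda$ for $|E|\le2$.

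\subsection{The loop equation}

Let $\eta_*\le\eta\le2$, $z_k=x_k+\ii\eta$ and $X_k=X_k^\eta=-\im L(z_k)$. Then $\alpha\asymp\sqrt{\kappa+\eta}$ and
\begin{equation}\label{sizes}
N\eta\alpha\gtrsim\eta/\eta_*\ge1,\qquad \Psi^2\asymp\frac\alpha{N\eta},\qquad \frac1{N\eta}\lesssim\Psi\lesssim\alpha .
\end{equation}
We write $Y=O_*(\e)$ if $\|Y\|_q\le C_q\e$ for all $q$. A family of numbers indexed by $k$, or by $(k,l)$, is $O_\Sigma(\e)$ if the sum of their absolute values is at most $C\e\,\E\Phi$. Both notations are uniform in the matrix indices. We abbreviate $\partial_k\partial_l$ by $\partial_{kl}$. For nonreal $z,w$ put
\[
\omega=\msc(z)\msc(w),\qquad Q(z,w)=\frac\omega{1-\omega}=\frac{\msc(z)-\msc(w)}{z-w}.
\]

\begin{proposition}\label{prop:loop}
For every $A$-admissible $\Phi$,
\begin{multline*}
N\,\E\big[\partial_k\Phi\;P(z_k)\big]=\Big(1-\frac2\beta\Big)Q(z_k,z_k)\,\E\partial_k\Phi\\
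-\frac1{\ii\beta}\sum_l\big(Q(z_k,z_l)-Q(z_k,\bar z_l)\big)\,\E\partial_{kl}\Phi+O_\Sigma\Big(1+\frac\Psi\eta\Big).
\end{multline*}
\end{proposition}

{\it Proof.} Put $\e=\Psi^3/\alpha+1/N$. Then $N\e\asymp1+\Psi/\eta$ and $\Psi^3\lesssim\e$.

\emph{Step 1. Entries of the resolvent.} By \eqref{schur}, $G_{ii}-\msc=\msc G_{ii}(u_i^{(i)}-\msc+Z_i)$. This is $O_*(\Psi)$ by \eqref{apri}, \eqref{strong} and \eqref{rank}. In particular $\im G_{ii}=O_*(\alpha)$, so the left side of \eqref{rank} is $O_*(\Psi^2)$. Hence
\begin{equation}\label{diag}
G_{ii}-\msc=\msc^2(u_i-\msc+Z_i)+O_*(\Psi^2).
\end{equation}
For $i\ne j$, the $\E_i$-moments of the sums in \eqref{off} are bounded by powers of $(\im G^{(i)}_{jj}/(N\eta))^{1/2}$. Since $G^{(i)}_{jj}=O_*(1)$, we first get $G_{ij}=O_*((N\eta)^{-1/2})$. Then \eqref{schur} gives $\im G_{jj}^{(i)}=O_*(\alpha)$. So the sums in \eqref{off} are $O_*(\Psi)$, and
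\begin{equation}\label{offd}
G_{ij}=O_*(\Psi)\quad(i\neq j),\qquad G_{ab}-G_{ab}^{(i)}=O_*(\Psi^2)\quad(a,b\ne i).
\end{equation}

Let $W$ denote $\partial_k\Phi$ or $\partial_{kl}\Phi$. If $Y=O_*(\e')$ is a function of $H$, then
\begin{equation}\label{cond}
\E[WY]=O_\Sigma(\e'),\qquad \E[WY]=\E[W\,\E_iY]+O_\Sigma(\e'\Psi).
\end{equation}
The first bound follows from admissibility. In the second, the difference of the two expectations equals $\E[(W-W')Y]$, and we use \eqref{diff} and \eqref{strong}.

\emph{Step 2. Products of two entries.} Let $z=z_k$ and $w\in\{z_k,z_l,\bar z_l\}$. Define $U_{ab}=\E[W\,G_{ab}(z)G_{ba}(w)]$. We claim that
\begin{equation}\label{SU}
(SU)_{ab}=\frac1NQ(z,w)\,\E W+O_\Sigma(\e).
\end{equation}
For $a\ne b$, \eqref{off} gives
\[
G_{ab}(z)G_{ba}(w)=\omega\sum_{i,j}h_{ai}G^{(a)}_{ib}(z)G^{(a)}_{bj}(w)h_{ja}+O_*(\Psi^3).
\]
The double sum is $O_*(\Psi^2)$. By \eqref{offd}, its $\E_a$-expectation is $\sum_is_{ai}G_{ib}(z)G_{bi}(w)+O_*(\Psi^3)$. For $a=b$ we have $U_{bb}=\omega\E W+O_\Sigma(\Psi)$, while $(SU)_{bb}=O_\Sigma(\Psi^2)$. Thus \eqref{cond} yields
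\begin{equation}\label{Teq}
\big((1-\omega S)U\big)_{ab}=\omega\delta_{ab}\,\E W+O_\Sigma(\Psi^3+\delta_{ab}\Psi).
\end{equation}
Since $S_\perp=R_\omega(1-\omega S)$, \eqref{Rbd} gives $(S_\perp U)_{ab}=O_\Sigma(\e)$.

It remains to find $\Pi U$. If $w$ is in the upper half plane, then $|1-\omega|\gtrsim|1/\msc(z)-\msc(w)|\ge\im\msc(w)\gtrsim\alpha$. Averaging \eqref{Teq} over $a$ and dividing by $1-\omega$ then gives \eqref{SU}. If $w=\bar z_l$, then $|z-w|\ge2\eta$ and
\[
(\Pi U)_{ab}=\E\Big[W\,\frac{G_{bb}(z)-G_{bb}(w)}{N(z-w)}\Big]=\frac1NQ(z,w)\,\E W+O_\Sigma\Big(\frac\Psi{N\eta}\Big).
\]
As $\Psi/(N\eta)\lesssim\e$, this proves \eqref{SU} in the second case too.

Next, pairing the entries of row $i$ gives
\[
\E_i[Z_i(z)Z_i(w)]=\frac2\beta\sum_{a,b}s_{ia}s_{ib}G^{(i)}_{ab}(z)G^{(i)}_{ba}(w)+O_*(1/N).
\]
Here we used the symmetry of $G^{(i)}$ for $\beta=1$, and $\E h_{ia}^2=0$ for $\beta=2$. The error comes from $h_{ii}$ and from the terms with $a=b$. We remove the upper index by \eqref{offd}, at a cost $O_*(\Psi^3+1/N)$. Then \eqref{cond} and \eqref{SU} give
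\begin{equation}\label{ZZ}
\E[W\,Z_i(z)Z_i(w)]=\frac2{\beta N}Q(z,w)\,\E W+O_\Sigma(\e).
\end{equation}

\emph{Step 3. The three terms of \eqref{Pid}.} Unless indicated otherwise, the spectral parameter is $z_k$. For the first term we write
\[
\E[\partial_k\Phi\,G_{ii}Z_i]=\E\big[Z_i\,\partial_k\Phi\,(G_{ii}-G_{ii}')\big]+\E\big[Z_i\,G_{ii}'\,(\partial_k\Phi-(\partial_k\Phi)')\big].
\]
By \eqref{GG}, $G_{ii}-G_{ii}'=\msc^2(Z_i-Z_i')+O_*(\Psi^2)$. Also $\log G_{ii}=\log\msc+(G_{ii}-\msc)/\msc+O_*(\Psi^2)$, by \eqref{apri}. So \eqref{LL} gives
\[
X_l-X_l'=\im\big[\msc(Z_i-Z_i')\big](z_l)+O_*(\Psi^2).
\]
We expand $(\partial_k\Phi)'$ to first order around $X$. The terms containing $Z_i'$ then vanish, since $Z_i'$ has mean zero given $H$. Hence
\[
\E[\partial_k\Phi\,G_{ii}Z_i]=\msc^2\,\E[\partial_k\Phi\,Z_i^2]
+\msc\sum_l\E\big[\partial_{kl}\Phi\;Z_i\,\im(\msc Z_i)(z_l)\big]+O_\Sigma(\Psi^3).
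\]
We use $\overline{Z_i(z_l)}=Z_i(\bar z_l)$, \eqref{ZZ}, and $\omega Q=Q-\omega$. The right side becomes
\[
\frac2{\beta N}Q(z_k,z_k)\,\E\partial_k\Phi+\frac1{\ii\beta N}\sum_l\big(Q(z_k,z_l)-Q(z_k,\bar z_l)\big)\E\partial_{kl}\Phi+O_\Sigma(\e).
\]

By \eqref{SU}, the second term of \eqref{Pid} contributes $N^{-1}Q(z_k,z_k)\E\partial_k\Phi+O_\Sigma(\e)$.

For the third term, \eqref{diag} shows that $(1-\msc^2S_\perp)v$ equals $\msc^2Z$ plus a multiple of $\mathbf 1$, up to entries $O_*(\Psi^2)$. The matrix $B=\msc^2(1-\msc^2S_\perp)^{-1}$ has bounded absolute row sums by \eqref{Rbd}, and $y\perp\mathbf 1$. Using also $y_i-y_i^{(j)}=O_*(\Psi^2)$, we get
\[
\frac1N\sum_iy_iv_i=\frac1N\sum_{i,j}B_{ij}\,y_i^{(j)}Z_j+O_*(\Psi^3).
\]
Since $\E_j[y_i^{(j)}Z_j]=0$, this term contributes $O_\Sigma(\Psi^3)$ by \eqref{cond}. Collecting the three terms proves the proposition. \qed

\subsection{Initial estimate for large $\eta$}

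\begin{lemma}\label{lem:init}
For every $t>0$ we have $\E\exp\big(t\sup_{|x|\le2}|\im L(x+2\ii)|\big)\le C_t$.
\end{lemma}

{\it Proof.} By Theorem \ref{thm:law} and $\partial_zL=-N\Delta$, it suffices to treat $x=0$. Let $z=\ii\eta$ with $\eta\ge2$. Then $\E_i|Z_i|^2\lesssim1/N$ deterministically.

We reveal the upper left $i\times i$ blocks of $H$ one after another. The variable $\im L(2\ii)$ differs from a function of $H^{(i)}$ by
$\arg(z+u_i^{(i)}+Z_i)-\arg(z+u_i^{(i)})$, which is at most $\min(\pi,|Z_i|)$ in absolute value. So its martingale increments are bounded and have conditional variance $O(1/N)$. Therefore $\im L(2\ii)-\E\im L(2\ii)$ has bounded exponential moments.

The same martingale and \eqref{rank} show that $u_i^{(i)}$ has variance $O(1/N)$. Hence so has $w_i=-1/G_{ii}$. Moreover $\im w_i\ge\eta$, so $\E G_{ii}=-1/\E w_i+O(N^{-1}\eta^{-3})$. Since $\E w_i=z+\E u_i+O(1/(N\eta))$, we get
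\[
|\E G_{ii}-\msc|\le\eta^{-2}\max_j|\E G_{jj}-\msc|+CN^{-1}\eta^{-3}.
\]
Thus $N|\E\Delta(\ii\eta)|\lesssim\eta^{-3}$. Integrating from $L(\ii\infty)=0$ gives $|\E L(2\ii)|\le C$. \qed

\subsection{Interpolation in $\eta$: proof of Theorem \ref{thm:comp}}

Define $f(\eta)=\E\Phi(X^\eta+g^\eta)$ for $\eta_*\le\eta\le2$. Then $f(\eta_*)=\E\Phi(X)$. Since $|\log\Phi(x+g)-\log\Phi(g)|\le A\max_k|x_k|$, Lemma \ref{lem:init} gives $f(2)\asymp\E\Phi(g)$. It remains to show that $f(\eta_*)\asymp f(2)$.

We have $\partial_\eta X_k^\eta=N\re\Delta(z_k)$ and $\Delta=(P-\Delta^2)/(z+2\msc)$. Also $N\Delta^2=O_*(\Psi/\eta)$ by \eqref{strong} and \eqref{sizes}. We condition on $g^\eta$ and apply Proposition \ref{prop:loop} to $\Phi(\cdot+g^\eta)$. Adding the derivative of the Gaussian covariance, we find
\begin{equation}\label{fprime}
f'=\sum_k\nu_k\,\E\partial_k\Phi+\sum_{k,l}\Big(K_{kl}+\frac12\mathcal C_{kl}'\Big)\E\partial_{kl}\Phi+O\Big(\frac1\alpha+\frac\Psi{\alpha\eta}\Big)f,
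\end{equation}
where
\[
\nu_k=\Big(1-\frac2\beta\Big)\re\frac{Q(z_k,z_k)}{z_k+2\msc(z_k)},\qquad
K_{kl}=-\frac1\beta\im\frac{Q(z_k,z_l)-Q(z_k,\bar z_l)}{z_k+2\msc(z_k)} .
\]
By \eqref{sizes}, the coefficient of the error term is $O(\eta^{-1/2}+\eta_*^{1/2}\eta^{-3/2})$. We now estimate $\nu_k$ and $K_{kl}+\frac12\mathcal C'_{kl}$.

\emph{Case 1: $\eta<\kappa$.} We saw that $Q(z_k,z_l)=O(1/\alpha)$. For $w=\bar z_l$ we use the identity
\[
Q(z,w)=\frac{z+2\msc(z)}{z-w}+\frac{\msc(w)}{\msc(z)-\msc(w)},
\]
whose last term is $O(1/\alpha)$. Hence $\nu_k=O(1/\kappa)$ and
\[
K_{kl}=\frac1\beta\im\frac1{z_k-\bar z_l}+O(1/\kappa)=-\frac1\beta\,\frac{2\eta}{(x_k-x_l)^2+4\eta^2}+O(1/\kappa)=-\frac12\mathcal C_{kl}'+O(1/\kappa).
\]

\emph{Case 2: $\eta>\kappa$.} Now $\mathcal C'=0$. Put $\chi=e^{3\pi\ii/4}\sqrt\eta$ and $\rho=\sqrt\eta+\kappa/\eta$. Expanding at the edge gives $\msc(z_k)=1+\chi(1+O(\rho))$. We also have $|1-\omega|\ge1-|\msc(z_k)|\gtrsim\sqrt\eta$ for both $w=z_l$ and $w=\bar z_l$. Therefore, with relative errors $O(\rho)$,
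\[
\frac1{z_k+2\msc(z_k)}\approx\frac1{2\chi},\qquad Q(z_k,z_l)\approx-\frac1{2\chi},\qquad Q(z_k,\bar z_l)\approx\frac1{\sqrt{2\eta}} .
\]
The leading terms of $\nu_k$ and $K_{kl}$ vanish, because $\chi^2=-\ii\eta$ and
\[
\re\frac1{4\chi^2}=0,\qquad \im\Big(\frac1{4\chi^2}+\frac1{2\chi\sqrt{2\eta}}\Big)=\frac1{4\eta}-\frac1{4\eta}=0 .
\]
Thus $|\nu_k|+|K_{kl}|\lesssim\rho/\eta$.

By admissibility, $\sum_k|\partial_k\Phi|+\sum_{k,l}|\partial_{kl}\Phi|\le3A\Phi$. In both cases \eqref{fprime} therefore gives
\[
|(\log f)'|\lesssim\frac1{\sqrt\eta}+\frac{\sqrt{\eta_*}}{\eta^{3/2}}+\frac\kappa{(\kappa+\eta)^2}.
\]
The integral of the right side over $[\eta_*,2]$ is bounded. This proves Theorem \ref{thm:comp}. \qed

\section{Estimates on the location of eigenvalues}

\subsection{From the field to the counting function}

There is an absolute constant $A_0$ such that
\[
\Big|\pi\mathbf 1(t\le s)-\operatorname{arccot}t+\frac t{1+t^2}\Big|\le\frac{A_0}{1+t^2},\qquad t\in\R,\quad|s|\le1,
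\]
where $\operatorname{arccot}$ takes values in $(0,\pi)$. Put $t=(\lambda-x_k)/\eta_*$, and integrate in $\lambda$ against $\sum_j\delta_{\lambda_j}-N\varrho_{sc}$. At $z=x_k+\ii\eta_*$ and for $|E-x_k|\le\eta_*$ we get
\[
\big|\pi D(E)+\im L+N\eta_*\re\Delta\big|\le A_0N\eta_*\big(\im\Delta+2\im\msc\big).
\]
In the window, $N\eta_*\im\msc\lesssim1$. Let $X^\pm$ be the fields of Theorem \ref{thm:comp} with $\zeta=-1\mp\ii A_0$. Then
\begin{equation}\label{sandwich}
X_k^--C\le\pi D(E)\le X_k^++C,\qquad |E-x_k|\le\eta_* .
\end{equation}
The same bounds hold for the left limit $D(E-)$. Energies $E>0$ are handled by passing to $-H$.

\medskip
{\it Proof of Theorem \ref{thm:rig}(i).} For $-2+N^{-2/3}\le E\le0$, take $\kappa=\min(E+2,1)$, $n=1$, $x_1=E$ and $\Phi(x)=e^{tx}$. The variance of $g$ is $\beta^{-1}\log(N\kappa^{3/2})$, and $N\kappa^{3/2}\asymp\hat n(E)$. So \eqref{laplace} follows from \eqref{sandwich} and Theorem \ref{thm:comp}. For smaller $E$ we use $-C\le D(E)\le D(-2+N^{-2/3})+C$. \qed

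\subsection{The maximum of the Gaussian field}

We use the following known result. Let $(\varphi_k)_{k=1}^n$, $n\ge4$, be a centered Gaussian vector with
\begin{equation}\label{logcov}
\big|2\E\varphi_k\varphi_l-\log n+\log(1+|k-l|)\big|\le A .
\end{equation}
Then, with constants depending only on $A$,
\begin{equation}\label{known}
\begin{gathered}
\P(\max\varphi>\ell(n)+y)\le Cye^{-2y},\qquad \P(\max\varphi<\ell(n)-y)\le Ce^{-cy}\qquad(y\ge1),\\
\P(\max\varphi>\ell(n)+y)\ge cye^{-2y}\qquad(1\le y\le c\sqrt{\log n}).
\end{gathered}
\end{equation}
The two bounds on the right tail are \cite[Proposition 1.1 and Lemma 2.2]{DRZ}, applied to $\sqrt2\varphi$ in dimension one. The left tail bound is \cite[Theorem 1.1]{Ac}, applied to the piecewise linear interpolation of $\sqrt2\varphi$.

Given a window, let $n$ be the power of two with $4\le n\eta_*/\kappa<8$, and let $x_k=-2+\kappa+k\kappa/n$. Then $n\asymp N\kappa^{3/2}$, and $\varphi=\sqrt{\beta/2}\,g$ satisfies \eqref{logcov} with an absolute constant. For $\theta>0$ define
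\[
F(x)=\frac1\theta\log\sum_ke^{\theta x_k},\qquad
\wt F(x)=\frac1\theta\log\frac{\sum_ke^{2\theta x_k}}{\sum_ke^{\theta x_k}},\qquad x\in\R^n .
\]
These smooth functions enclose the maximum:
\begin{equation}\label{FF}
2\max x-F(x)\le\wt F(x)\le\max x\le F(x).
\end{equation}

\begin{lemma}\label{lem:gauss}
For a suitable absolute constant $\theta$, the bounds \eqref{known} hold with $F(\varphi)$ or $\wt F(\varphi)$ in place of $\max\varphi$.
\end{lemma}

{\it Proof.} We first bound the right tail of $F$. For an integer $s\ge16$, let $\varphi^{[s]}$ be defined like $\varphi$, with $2^{-s}\eta_*$ and $2^sn$ in place of $\eta_*$ and $n$. It satisfies \eqref{logcov} with $2^sn$ in place of $n$. Its restriction to the points $x_k$ has the law of $\varphi+\varphi'$, where $\varphi'$ is independent of $\varphi$. By \eqref{cov}, $2\E(\varphi'_k)^2=s\log2$, and $2\E\varphi_k'\varphi_l'\le3$ for $k\ne l$. Hence $\E(\varphi'_k-\varphi'_l)^2\ge s/2$.

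By Sudakov's inequality and Gaussian concentration, there is an absolute constant $b$ such that the maximum of $\varphi'$ over any $e^{bs}$ or more indices exceeds $3s$ with probability at least $1/2$. Since $\ell(2^sn)\le\ell(n)+s$, it follows that
\[
\P\big(\#\{k:\varphi_k>\ell(n)+y-s\}\ge e^{bs}\big)\le2\,\P\big(\max\varphi^{[s]}>\ell(2^sn)+y+s\big)\le C(y+s)e^{-2(y+s)}.
\]
Sum over $s$. Outside an event of probability $Cye^{-2y}$, none of these events occurs and $\max\varphi\le\ell(n)+y$. With $\theta=b+1$ we then have
\[
\sum_ke^{\theta(\varphi_k-\ell(n)-y)}\le e^{16b}+\sum_{s\ge16}e^{b(s+1)-\theta s}\le C .
\]
This proves $\P(F(\varphi)>\ell(n)+y)\le Cye^{-2y}$.

By \eqref{FF}, only the lower bound on the right tail and the bound on the left tail of $\wt F$ remain. Writing $\ell=\ell(n)$, we have
\begin{align*}
\P(\wt F>\ell+y)&\ge\P(\max\varphi>\ell+y+t)-\P(F>\ell+y+2t),\\
\P(\wt F<\ell-y)&\le\P(\max\varphi<\ell-y/3)+\P(F>\ell+y/3).
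\end{align*}
The claims follow if we take for $t$ a large constant. \qed

\subsection{Proof of Theorem \ref{thm:rig}(ii)}

Let $\phi(t)=(1+e^{-3t})^{-1}$. The functions $\phi(\pm F(x)-a)$ and $\phi(\pm\wt F(x)-a)$ are admissible, with a constant independent of $n$ and $a$. To see this, let $p^\theta=\nabla F$ and take $p=(p^\theta+p^{2\theta})/2$. We have $\partial_lp_k^\theta=\theta p_k^\theta(\delta_{kl}-p_l^\theta)$. By induction, a derivative of order $r\le4$ of $F$ or $\wt F$ is bounded by $C\pi_r$. The same is true of a product of derivatives of total order $r$. Since $|\phi^{(r)}|\lesssim\phi$, the chain rule proves the claim. Admissibility is preserved under $x\mapsto\pm\sqrt{\beta/2}\,x$.

Fix a window and a sign, and let $M=\pi\sqrt{\beta/2}\,\sup(\pm D)-\ell(n)$, with the supremum taken over the window. We combine \eqref{sandwich}, \eqref{FF} and Theorem \ref{thm:comp}, and use that $-\varphi$ has the law of $\varphi$. This gives
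\begin{gather*}
\E\phi\big(\wt F(\varphi)-\ell(n)-y\big)\lesssim\E\phi(M-y)\lesssim\E\phi\big(F(\varphi)-\ell(n)-y\big),\\
\E\phi(-M-y)\lesssim\E\phi\big(\ell(n)-\wt F(\varphi)-y\big).
\end{gather*}
For any random variable $Y$ we have $\E\phi(Y-y)=\int\phi'(t)\P(Y>y+t)\,\rd t$, and $\phi'(t)\le3e^{-3|t|}$. So Lemma \ref{lem:gauss} yields both bounds \eqref{tails} for $M$. It also yields $\E\phi(M-y)\ge cye^{-2y}$ for $1\le y\le c\sqrt{\log n}$. On the other hand, the upper bound on the right tail of $M$ gives, for $t_0\ge1$,
\[
\E\phi(M-y)\le\P(M>y-t_0)+C\,t_0e^{-t_0}\,ye^{-2y}.
\]
Choosing a large constant $t_0$ proves \eqref{lower} for $M$, with $n$ in place of $J$.

If $J$ exceeds a large constant, then $I_J$ contains a window with $n\asymp J$. This gives \eqref{lower} and the left tail bound for $M_J$. For bounded $J$, \eqref{lower} is void if $c$ is small, and $M_J\ge-\ell(J)$ is bounded below.

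For the right tail, the windows with $\kappa=2^{-j}$ and their mirror images cover the set $|E|\le2-2N^{-2/3}$. Those that meet $I_J$ have sizes $n\lesssim J$, which decrease geometrically in $j$. Moreover $\ell(J)-\ell(n)\ge c\log(J/n)-C$. A union bound over these windows gives a total of $Cye^{-2y}$. On each of the two remaining half-lines, $|D|$ is bounded by a constant plus its value at the endpoint. By part (i), this value has a tail $O(e^{-3y})$. This completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:eig}}

Put $D_j=Nn_{sc}(\lambda_j)-j+\frac12$. Then $\sup_E|D(E)|=\max_j|D_j|+\frac12$. By \eqref{laplace} with $t=\pm1$ and a union bound, the event
\[
\Omega_y=\big\{|D(\gamma_j)|\le\log(1+\hat j)+y\ \text{ for all }j\big\},\qquad y\ge1,
\]
has probability $1-O(e^{-y})$. If $\pm D_j>r$ for an integer $r\ge0$, then $|D(\gamma_{j\pm r})|>r$. Hence $|D_j|\lesssim\log(1+\hat j)+y$ on $\Omega_y$. In particular there is $j_0(y)$ such that $|D_j|\le\hat j/4$ for $\hat j\ge j_0$. For these $j$, Taylor's formula for the inverse of $n_{sc}$ gives
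\[
N\varrho_{sc}(\gamma_j)(\lambda_j-\gamma_j)=D_j+O(D_j^2/\hat j)=D_j+O(y^2).
\]
The indices with $\hat j<\log N$ have $|D_j|\lesssim\log\log N+y$. So Theorem \ref{thm:rig}(ii) with $J=N$ proves the assertion under (A)--(D).

To include the indices with $\hat j<j_0$, it suffices to show that
\begin{equation}\label{outl}
\lim_{t\to\infty}\limsup_{N\to\infty}\P\big(\lambda_N>2+tN^{-2/3}\big)=0,
\end{equation}
and the same for $-H$. We use two results of \cite{EYY}, valid under (A)--(C) and \eqref{subexp}. By Theorem 2.1(iii) there, $\P(\|H\|>3)\to0$. By Theorem 2.4 there, for two ensembles whose entries have the same first and second moments, the distribution functions of $N^{2/3}(\lambda_N-2)$ agree up to a shift $N^{-c}$ and an error $N^{-c}$. So we may replace $H$ by the bounded ensemble $\wt H$ of Proposition \ref{prop:swap}.

Take $\eta=N^{-2/3}$ and $E=2+t\eta\le4$, with an integer $t\ge1$. Then $N\eta\alpha\asymp t^{1/2}$ and $N\eta\im\msc\asymp t^{-1/2}$. Apply \eqref{refined} with $\Phi=1$. Together with \eqref{Lam} it gives
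\[
N\eta\|\im m\|_8\lesssim t^{-1/2}+\Psi/\alpha\lesssim t^{-1/4}.
\]
An eigenvalue within distance $\eta$ of $E$ forces $N\eta\im m\ge1/2$. This has probability $O(t^{-2})$. Summing over $t$ proves \eqref{outl}. \qed

\section{Proof of Lemma \ref{lem:weak}}\label{sec:weak}

\subsection{Setup}

Fix $E$ and regard all quantities as functions of $\eta$. Choose $\e\in\{\e_0,\e_0/16\}$ so that $\alpha_0\le\e/4$ or $\alpha_0\ge2\e$, and put $\eta_0=10/\e$. If $\cE\le\e$, then $|\Delta|\le4\Lambda+\e/4$ in the first case, by \eqref{Lam}, and $|\Delta|=\Lambda$ in the second. Since $\cE\le\max|y_i|+|\Delta|$, Lemma \ref{lem:stab} provides $c_0>0$ such that, for $\eta\le\eta_0$,
\begin{equation}\label{gap}
\cE\le\e\ \text{ and }\ d\le c_0\quad\Longrightarrow\quad\cE\le\e/2 .
\end{equation}
We have $\cE(\eta_0)\le2/\eta_0\le\e/2$. Let $\eta_l=\eta_0(1+\tau)^{-l}$. As $\eta|\partial_\eta u_i|\le|u_i|$, and likewise for $\msc$, we can fix a small $\tau\in(0,1)$ such that
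\begin{equation}\label{cont}
\cE(\eta_{l-1})\le\e/2\quad\Longrightarrow\quad\cE\le\e\ \text{ on }[\eta_l,\eta_{l-1}].
\end{equation}

For $|T|=2$, let $B=G^{(T)}$ be the resolvent of the minor without the rows and columns in $T$. Schur's formula reads
\begin{equation}\label{block}
-(G_{TT}^{-1})_{ij}=\delta_{ij}\Big(z+\sum_{a\notin T}s_{ia}B_{aa}\Big)+Z^T_{ij},\qquad
Z^T_{ij}=-h_{ij}+\sum_{a,b\notin T}h_{ia}B_{ab}h_{bj}-\delta_{ij}\sum_{a\notin T}s_{ia}B_{aa}.
\end{equation}
By the Cauchy--Schwarz inequality and the Ward identity, each of the functions $F=G_{TT}$, $-G_{TT}^{-1}$, $-1/G_{ii}$ satisfies $\eta\|\partial_\eta F\|\le\|\im F\|\le\|F\|$. Hence
\begin{equation}\label{mono}
\eta\,\Gamma_T(\eta)\ \text{ is nondecreasing in }\eta .
\end{equation}
Let $\Gamma=\max_T\Gamma_T$. The formula $B=G-G_{\cdot T}G_{TT}^{-1}G_{T\cdot}$ gives $\max|B_{ab}|\le3\Gamma^3$. From \eqref{block} we also have the deterministic bound $\Gamma\le CN^2$ for $\eta\ge1/N$.

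Put $K=\eta_0+10$ and $\gamma=1/(100q)$. Let $c_1$ be a small constant, fixed below. We consider only those $l$ with $N\eta_l\ge1/c_1$. We call $l$ \emph{high} if $N\eta_l\ge N^\gamma$, and \emph{low} otherwise. Set $M_l=24K^3$ for high $l$, and $M_l=N^{4\gamma}$ for low $l$. Define the exceptional event
\[
\cB_l(T)=\Big\{\max|B_{ab}|\le M_l,\quad \frac1N\im\tr B\le4,\quad \|Z^T\|>c_1\quad\text{at }\eta=\eta_l\Big\}.
\]
Suppose that at $\eta_l$ we have $\cE\le\e$ and $\max|B_{ab}|\le M_l$, and that $\cB_l(T)$ does not occur. Applying \eqref{rank} twice, we see that $N^{-1}\im\tr B\le4$, and that $-G_{TT}^{-1}$ is within $O(c_1)$ of the diagonal matrix with entries $z+u_i$. These entries have modulus between $3/4$ and $K-2$. We fix $c_1$ so small that this implies
\begin{equation}\label{good}
\Gamma_T(\eta_l)\le K,\qquad |G_{ii}+(z+u_i)^{-1}|\le c_0/2\quad(i\in T).
\end{equation}
So far all constants depend only on $\delta_0$ and $C_0$.

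\subsection{Probability of the exceptional events}

We claim that, if $\delta$ is small enough,
\begin{equation}\label{Bprob}
\Q(\cB_l(T))\le CN^{-4q-3}\quad(l\text{ high}),\qquad \Q(\cB_l(T))\le C(N\eta_l)^{-2q}\quad(l\text{ low}).
\end{equation}
Condition on the minor. By regularity, the conditional density of the two rows in $T$ is at most $A^2$. So we may work under $\P$, with a deterministic $B$ that satisfies the first two conditions in $\cB_l(T)$. Write $M=M_l$ and $\eta=\eta_l$. By the Ward identity,
\[
\frac1N\sum_b\big(|B_{ab}|^2+|B_{ba}|^2\big)\le\frac{2M}{N\eta},\qquad \frac1{N^2}\sum_{a,b}|B_{ab}|^2\le\frac4{N\eta}.
\]

For $i\in T$ and $a\notin T$, split $h_{ia}=h^\circ_{ia}+h^\bullet_{ia}$, where $h^\circ_{ia}$ is $h_{ia}\mathbf 1(|h_{ia}|\le N^{-1/8})$ minus its mean. Let $\nu$ be the number of these entries with $|h_{ia}|>N^{-1/8}$. By \eqref{trunc},
\[
\P(\nu\ge k)\le(CN^{-1/2})^k,\qquad \sum_a|h^\bullet_{ia}|\le\varsigma:=\delta\nu+CN^{-5/8},\qquad
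\sum_a\big|\E|h_{ia}^\circ|^2-s_{ia}\big|\le CN^{-3/4}.
\]
For $r\ge2$ and deterministic $w_a$, Rosenthal's inequality gives
\begin{equation}\label{ros}
\Big\|\sum_aw_ah^\circ_{ia}\Big\|_{L^r}\le C_r\Big[\Big(\frac1N\sum_a|w_a|^2\Big)^{1/2}+N^{-1/8}\max_a|w_a|\Big].
\end{equation}
Thus the sums $\sum_bB_{ab}h^\circ_{bj}$ and $\sum_ah^\circ_{ia}B_{ab}$ have $L^r$ norm at most $C_rM((N\eta)^{-1/2}+N^{-1/8})$. Take $r$ large. With probability $1-O(N^{-4q-3})$, the largest modulus $\wt M$ of these sums is at most $M$ for high $l$, and at most $N^\gamma M$ for low $l$.

Next, let $Z^\circ_{ij}$ be $\sum_{a,b}h^\circ_{ia}B_{ab}h^\circ_{bj}$ minus its mean. For $r\ge40$,
\begin{equation}\label{quad}
\|Z_{ij}^\circ\|_{L^r}\le C_r\big((N\eta)^{-1/2}+MN^{-1/10}\big).
\end{equation}
For $i=j$, the terms with $a=b$ are bounded by Rosenthal's inequality for the variables $|h^\circ_{ia}|^2$. For the remaining terms we may assume, by decoupling, that the two rows are independent. We then apply \eqref{ros} with $w_a=\sum_bB_{ab}h^\circ_{bj}$, omitting $b=a$ if $i=j$. The first term on the right of \eqref{ros} is bounded by Minkowski's inequality and a second use of \eqref{ros}. For the second term we use $\|\max_a|w_a|\|_{L^r}\le C_rN^{1/r}M$. This proves \eqref{quad}.

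Since $MN^{-1/10}\le N^{-0.06}$, \eqref{quad} with large $r$ shows that $\P(|Z_{ij}^\circ|>c_1/4)$ obeys the bounds in \eqref{Bprob}. Finally,
\[
|Z^T_{ij}-Z^\circ_{ij}|\le\delta+CMN^{-3/4}+2\varsigma\wt M+\varsigma^2M .
\]
For high $l$ we have $\nu\le8q+6$ with probability $1-O(N^{-4q-3})$. The right side is then at most $c_1/4$, if $\delta$ is small in terms of $q$, $K$ and $c_1$. For low $l$ we have $\nu=0$, except with probability $CN^{-1/2}\le C(N\eta)^{-2q}$. The right side is then $\delta+o(1)$. This proves \eqref{Bprob}, with a choice of $\delta$ that does not depend on $A$.

\subsection{Continuity argument}

Let $\Xi$ be the event that no $\cB_l(T)$ with high $l$ occurs. Then $\Q(\Xi^c)\le CN^{-4q}$. Since $\Gamma\le CN^2$, the event $\Xi^c$ is negligible for both assertions of the lemma.

On $\Xi$ we have $\Gamma(\eta_l)\le K$ and $\cE(\eta_l)\le\e/2$ for all high $l$, by induction on $l$. Indeed, at $\eta_l$ we have $\cE\le\e$ and $\max|B_{ab}|\le M_l$. This is trivial for $l=0$, and otherwise follows from \eqref{cont} and \eqref{mono}. So \eqref{good} holds for all $T$, and \eqref{gap} completes the step. By \eqref{mono}, it follows that $\Gamma\le2KN^\gamma$ for all $\eta\in[1/N,\eta_0]$. Thus on $\Xi$ the condition $\max|B_{ab}|\le M_l$ holds for every low $l$ as well.

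For low $l$ define
\[
Y_l(T)=\sum_{j\le l,\ j\text{ low}}\frac{\eta_j}{\eta_l}\,\mathbf 1(\cB_j(T)).
\]
By \eqref{Bprob} and Minkowski's inequality, $\|Y_l(T)\|_{L^q(\Q)}\le C(N\eta_l)^{-2}$. Let $l_*$ be the first index with $\cE(\eta_{l_*})>\e/2$, or $l_*=\infty$ if there is none. On $\Xi\cap\{l_*\ge l\}$ we have, at $\eta_l$,
\begin{equation}\label{Ybd}
\Gamma_T\le K+2KY_l(T),\qquad |G_{ii}+(z+u_i)^{-1}|\le c_0/2+CY_l(T)\quad(i\in T).
\end{equation}
If $Y_l(T)=0$, this is \eqref{good}. Otherwise $Y_l(T)\ge1$. We then take the first $j$ for which $\cB_j(T)$ occurs, use \eqref{good} at $\eta_{j-1}$, and apply \eqref{mono}.

For each $i$ choose a set $T_i\ni i$. If $l_*=l$, then $d(\eta_l)>c_0$ by \eqref{gap} and \eqref{cont}. So \eqref{Ybd} forces $N^{-1}\sum_iY_l(T_i)\ge c$. By Markov's inequality,
\[
\Q(\Xi\cap\{l_*=l\})\le C(N\eta_l)^{-2q}.
\]
Summing over $l$ and using \eqref{cont} proves the bound on $\Q(\cE>\e_0)$. For $\eta$ below the last grid point this bound is trivial, since $N\eta\le C$.

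Finally, on $\Xi\cap\{l_*=j\}$ with $j<l$, \eqref{mono} and \eqref{Ybd} give $\Gamma_T(\eta_l)\le(\eta_j/\eta_l)(K+2KY_j(T))$. Hence
\[
\|\mathbf 1_\Xi\,\Gamma_T(\eta_l)\|_{L^q(\Q)}\le C+C\sum_{j<l}\frac{\eta_j}{\eta_l}(N\eta_j)^{-2}\le C .
\]
By \eqref{mono} this extends to all $\eta\in[1/N,10]$. Lemma \ref{lem:weak} is proved. \qed

\end{document}
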